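# Quantum mechanics from compatible gambles: a derivation with errors independent of the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Benavoli, Facchini and Zaffalon obtained the four postulates of quantum mechanics from rules of rational gambling. One of their rules makes the gambler add bets on incompatible measurements. We keep additivity only for bets that a single measurement can settle. If the gambler's buying and selling prices for events differ by at most $\varepsilon$, then in every dimension $n\ge3$ all her prices are within $C\varepsilon$ per unit stake of Born's rule for one density matrix, where $C$ does not depend on $n$. The order $\varepsilon$ is optimal, and $n=2$ must be excluded. We deduce a representation theorem whose exact case is the original one, and dimension-free approximate forms of the other three postulates. The main step is a noncommutative Kalton–Roberts theorem: a bounded, nearly additive function on projectors is uniformly close to a linear one.

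## I. Introduction

Benavoli, Facchini and Zaffalon (BFZ) [1] derived the four axioms of finite-dimensional quantum mechanics (QM) from the requirement that a subject, Alice, bets coherently. Their central result identifies coherent sets of strictly desirable Hermitian matrices with closed convex sets of density matrices. It assumes that if Alice accepts $G$ and $H$, she accepts $G+H$, even when $G$ and $H$ do not commute. This is a gambling version of von Neumann's additivity postulate, and it is open to Bell's objection [2]: no single measurement reveals the values of all three observables.

Gleason's theorem [3], and Pitowsky's gambling argument based on it [4], avoid that assumption. In exchange they require Alice to give each event an exact probability, the same in every measurement containing the event.

This paper has two aims:

- to derive the axioms for a subject who is imprecise and who is coherent only within each measurement;
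- to bound the resulting errors independently of the dimension.

The second aim matters because dimension grows exponentially with the number of particles.

We reach both by proving that Gleason's theorem is stable, with linear error and an absolute constant. The corresponding statement for Boolean algebras is the Kalton–Roberts theorem [5]. It can be applied to projectors one measurement at a time [6], but the approximant then depends on the measurement. We find one approximant for all measurements. To our knowledge, no such bound uniform in the dimension was known.

### A. Outline of the paper

Section II recalls classical desirability, and Section III defines local coherence. Section IV gives the stability and representation theorems. Sections V–VII treat measurement, time evolution and composition. Section VIII compares the results with earlier work, and Section IX concludes. Proofs are in the Appendix.

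## II. Probability and desirability

A gamble on an experiment with $n$ outcomes is a vector $g\in\mathbb R^n$ of payoffs. A set of desirable gambles is *coherent* if it excludes $0$, contains every nonzero nonnegative vector, and is closed under sums and positive scaling.

The lower prevision of $g$ is the supremum of the prices $c$ for which $g-c$ is desirable. For a coherent set, it equals $\min_p\sum_i p_ig_i$, where $p$ ranges over a nonempty compact convex set of probability vectors, called the *credal set* [7]. Every coherent set is also an intersection of maximal coherent sets, and the credal set of a maximal one is a single point [8].

## III. Local quantum desirability

Let $\mathcal H_n$ be the space of Hermitian $n\times n$ matrices and $\mathcal P_n$ the set of projectors of all ranks, which we call events. The operator, trace and Hilbert–Schmidt norms are $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$. The *stake* of $G\in\mathcal H_n$ is $\operatorname{osc}G=\lambda_{\max}(G)-\lambda_{\min}(G)$.

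A measurement is a family $\Pi=\{\Pi_1,\dots,\Pi_n\}$ of orthogonal rank-one projectors. The gamble $G=\sum_i g_i\Pi_i$ pays $g_i$ when $\Pi$ is performed and gives outcome $i$. Two gambles can thus be settled together exactly when they commute.

**Definition III.1.** A set $\mathcal K\subseteq\mathcal H_n$ is a **locally coherent set of desirable gambles (LDG)** if:

- **(L1)** $0\notin\mathcal K$;
- **(L2)** $G\in\mathcal K$ whenever $G\gneq0$, that is, $G\ge0$ and $G\neq0$;
- **(L3)** $\lambda G\in\mathcal K$ whenever $G\in\mathcal K$ and $\lambda>0$;
- **(L4)** $G+H\in\mathcal K$ whenever $G,H\in\mathcal K$ **and $GH=HG$**.

A coherent set of strictly desirable gambles (SDG) in the sense of BFZ satisfies (L4) for all pairs. It is also *open*: each $G\in\mathcal K$ satisfies either $G\gneq0$ or $G-\Delta\in\mathcal K$ for some $\Delta>0$.

Alice's lower and upper previsions are
$$\underline{\mathbb P}(G)=\sup\{c:G-cI\in\mathcal K\},\qquad \overline{\mathbb P}(G)=-\underline{\mathbb P}(-G).$$
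So $\underline{\mathbb P}(G)>0$ implies $G\in\mathcal K$, which in turn implies $\underline{\mathbb P}(G)\ge0$. On the gambles of any one measurement an LDG is classically coherent, and hence has a classical credal set.

**Definition III.2.** The **imprecision** of an LDG is $\sup_{P\in\mathcal P_n}\big(\overline{\mathbb P}(P)-\underline{\mathbb P}(P)\big)$. An LDG is **$\varepsilon$-resolvable** if it is the intersection of a nonempty family of LDGs of imprecision at most $\varepsilon$.

A resolvable subject may be completely ignorant. We ask only that, for each gamble she does not accept, she could sharpen her prices to within $\varepsilon$ without having to accept it. Classically this is always possible with $\varepsilon=0$.

*Example 1 (Quantum coin).* For $n=2$, distinct measurements share only the events $0$ and $I$. Any choice of one probability vector per measurement therefore defines an LDG of imprecision zero. Alice may give probability one to three rank-one projectors with $P_1+P_2+P_3=\frac32I$. She then accepts each $P_j-\frac34I$, although these gambles sum to $-\frac34I$. No density matrix is close to her prices.

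## IV. First axiom of QM

The first axiom says that a system is described by a density matrix. We first solve the problem for functions on events and then return to gambles.

### A. Born's rule and the stability of Gleason's theorem

Call $\mu:\mathcal P_n\to\mathbb R$ **$\varepsilon$-additive** if
$$|\mu(P+Q)-\mu(P)-\mu(Q)|\le\varepsilon\quad\text{whenever }PQ=0.$$
We assume neither continuity nor measurability.

**Theorem IV.1 (Stable Gleason theorem).** *There is an absolute constant $C_0$ with the following property. If $n\ge3$ and $\mu:\mathcal P_n\to\mathbb R$ is bounded and $\varepsilon$-additive, then some $R\in\mathcal H_n$ satisfies*
$$|\mu(P)-\operatorname{Tr}(PR)|\le C_0\varepsilon\quad\text{for all }P\in\mathcal P_n.$$
*If also $0\le\mu\le1$ and $\mu(I)=1$, then $R$ can be taken to be a density matrix, with $3C_0$ in place of $C_0$.*

The proof reduces the problem to *effects*, the matrices $0\le A\le I$. For these we prove a stable form of Busch's theorem [9].

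**Theorem IV.2.** *Let $n\ge1$, and let $h$ be a bounded real function on effects. Suppose that $|h(A+B)-h(A)-h(B)|\le\delta$ whenever $A$, $B$ and $A+B$ are effects. Then some $R\in\mathcal H_n$ satisfies $|h(A)-\operatorname{Tr}(AR)|\le1440\,\delta$ for all effects $A$.*

The dimension drops out for the following reason. Any list of bounded gambles with sum zero can be placed on the vertices of a 3-regular expander graph and split into bounded transfers along its edges. Each gamble is a sum of only three transfers, and each transfer occurs twice with opposite signs. The error per gamble is therefore bounded, however long the list is.

### B. The representation theorem

A *quantum credal set* is a nonempty closed convex set $\mathcal M$ of density matrices. BFZ proved that the SDGs are exactly the sets
$$\mathcal M^\circ=\{G\gneq0\}\cup\{G:\operatorname{Tr}(G\rho)>0\text{ for all }\rho\in\mathcal M\}.$$
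From now on $C=3C_0+1$.

**Theorem IV.3 (Representation theorem).** *Let $n\ge3$ and let $\mathcal K$ be an LDG.*

*(a) If $\mathcal K$ has imprecision at most $\varepsilon$, there is a density matrix $\rho$ such that*
$$|\underline{\mathbb P}(G)-\operatorname{Tr}(G\rho)|\le C\varepsilon\operatorname{osc}G\quad\text{for all }G\in\mathcal H_n.\tag{1}$$

*(b) If $\mathcal K$ is $\varepsilon$-resolvable, there is a quantum credal set $\mathcal M$ such that*
$$\Big|\underline{\mathbb P}(G)-\min_{\rho\in\mathcal M}\operatorname{Tr}(G\rho)\Big|\le C\varepsilon\operatorname{osc}G\quad\text{for all }G\in\mathcal H_n.$$

*(c) $\mathcal K$ is open and $0$-resolvable if and only if it is an SDG.*

When (1) holds we say that $\rho$ *represents* $\mathcal K$. Example 1 shows that the condition $n\ge3$ is needed. The next example shows that the error term is needed and that its order is optimal.

*Example 2 (Quantum die).* Let $n=3$, $0<\theta\le\frac16$ and $u=(\frac13,\frac13,\frac13)$. Let $P_1,\dots,P_4$ project onto $(1,1,1)$, $(1,-1,-1)$, $(-1,1,-1)$ and $(-1,-1,1)$. These projectors sum to $\frac43I$, and no measurement contains two of them. Assign credal sets as follows.

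- If a measurement contains some $P_j$, list it first and take the convex hull of $u+\theta(4,-2,-2)$, $u+\theta(1,1,-2)$ and $u+\theta(1,-2,1)$.
- Otherwise take the convex hull of the permutations of $u+\theta(-2,1,1)$.

In every measurement containing it, $P_j$ has the probability interval $[\frac13+\theta,\frac13+4\theta]$. Every other rank-one event has the interval $[\frac13-2\theta,\frac13+\theta]$. A gamble belonging to two different measurements has the form $\alpha I+\beta P$ with $P$ of rank one. The credal sets therefore define a single function $\underline{\mathbb P}$, and $\{G\gneq0\}\cup\{G:\underline{\mathbb P}(G)>0\}$ is an LDG of imprecision $\varepsilon=3\theta$.

Every density matrix gives some $P_j$ a probability of at most $\frac13$, whereas $\underline{\mathbb P}(P_j)=\frac13+\theta$. So every quantum credal set has error at least $\varepsilon/3$.

### C. Interpretation of the first axiom

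Part (c) says that additivity for incompatible gambles need not be postulated. It follows from classical coherence within each measurement, provided that Alice's indecision can be resolved.

Part (b) limits the Dutch books that remain when her indecision can be resolved only to within $\varepsilon$. If $G_1,\dots,G_N\in\mathcal K$ and $\sum_iG_i\le-\ell I$, then taking the trace against any $\rho\in\mathcal M$ gives
$$\ell\le C\varepsilon\sum_i\operatorname{osc}G_i .$$
Her loss per unit stake is at most $C\varepsilon$, whatever the number of gambles and the size of the system.

## V. Second axiom of QM

The second axiom says that observing an event $E$ replaces $\rho$ by $E\rho E/\operatorname{Tr}(E\rho)$. BFZ define conditioning through the map $G\mapsto EGE$ on all gambles. We constrain only the gambles that commute with $E$. For these, $EG$ is an ordinary bet that is called off if $E$ fails.

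Say that $\mathcal K'$ is an **update of $\mathcal K$ on $E$** if $G\in\mathcal K'$ whenever $GE=EG$ and $EG\in\mathcal K$.

**Theorem V.1.** *Let $\mathcal K,\mathcal K'$ be LDGs of imprecision at most $\varepsilon$, represented by $\rho,\rho'$. Suppose that $\mathcal K'$ is an update of $\mathcal K$ on $E$ and that $q=\operatorname{Tr}(E\rho)>0$. Then*
$$\Big\|\rho'-\frac{E\rho E}{q}\Big\|_1\le\frac{4C\varepsilon}{q}+2\sqrt{C\varepsilon}.$$

Classical conditioning thus also fixes, approximately, Alice's new prices for gambles incompatible with $E$.

## VI. Third axiom of QM

The third axiom says that a closed system evolves unitarily. BFZ derive it from a map that transports gambles in time and is linear on all of $\mathcal H_n$. We transport only events, and we ask that exclusive alternatives combine approximately correctly.

**Theorem VI.1.** *There is an absolute constant $C_1$ with the following property. Let $n\ge3$, and let $\phi:\mathcal P_n\to\mathcal P_n$ be onto, with*
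$$\|\phi(P+Q)-\phi(P)-\phi(Q)\|\le\varepsilon\quad\text{whenever }PQ=0.$$
*Then some unitary or anti-unitary $U$ satisfies $\|\phi(P)-U^\dagger PU\|\le C_1\varepsilon$ for all $P$.*

Suppose that $\rho$ represents Alice's initial beliefs, and that she later prices $P$ as she initially priced $\phi(P)$. Her later prices for events are then within $(C+C_1)\varepsilon$ of those given by $U\rho U^\dagger$. As in [1], the anti-unitary case corresponds to time reversal.

## VII. Fourth axiom of QM

The fourth axiom assigns a product state to independent systems. Let $\mathcal K$ be an LDG on $\mathbb C^n\otimes\mathbb C^m$, with $n,m\ge2$, and call the two factors $A$ and $B$. Say that $B$ is **irrelevant** to $A$ if
$$\underline{\mathbb P}(G\otimes I)>0\ \Longrightarrow\ \underline{\mathbb P}(G\otimes Q)\ge0\quad\text{for all }G\in\mathcal H_n,\ Q\in\mathcal P_m.$$
In words, making a favourable bet on $A$ contingent on an event of $B$ does not make it unfavourable. This compares only commuting gambles.

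**Theorem VII.1.** *Let $\mathcal K$ have imprecision at most $\varepsilon$ and be represented by $\rho$, with partial traces $\rho^A,\rho^B$. Then $\rho^A$ represents the marginal $\{G:G\otimes I\in\mathcal K\}$. If $B$ is irrelevant to $A$, then*
$$\big|\operatorname{Tr}\big((P\otimes Q)(\rho-\rho^A\otimes\rho^B)\big)\big|\le2C\varepsilon\quad\text{for all }P\in\mathcal P_n,\ Q\in\mathcal P_m.$$

For $\varepsilon=0$ this gives $\rho=\rho^A\otimes\rho^B$. The first statement also shows that the beliefs of Example 1 are not the marginal of any precise LDG on two quantum coins.

## VIII. Similarity and difference with earlier work

**Gambling derivations.** The Gleason-type theorem of BFZ [10] includes $n=2$ but retains additivity for all pairs of gambles. De Vos, de Cooman, Erreygers and De Bock [11] derive the BFZ models from postulates on reward functions. Duarte [12] represents incomplete preferences, assuming independence for mixtures of arbitrary effects. These representations are exact and use the linear structure across incompatible measurements. Hrushovski and Pitowsky [13] obtain finite approximate forms of Gleason's theorem in a fixed dimension, by compactness.

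For $\varepsilon=0$, Theorems IV.1, IV.2, V.1 and VI.1 reduce to known results [3, 9, 14, 15]. Our contribution is the case $\varepsilon>0$, uniformly in $n$.

**Stability.** Ho and Kania [16] improve the constant in the Kalton–Roberts theorem. Kania [6, Theorem 12.4] transfers that theorem to the individual Boolean blocks of an orthomodular lattice. Theorem IV.1 is global on $\mathcal P_n$. Our method also shows that the compact and the bounded operators on a Hilbert space are K-spaces (Corollary A.8), which is posed as an open question in [17].

Dimension-free stability fails for maps that nearly preserve transition probabilities between pure states [18]. It also fails for approximate isometries of the state space, although it holds for those of the whole positive cone [19]. Theorem VI.1 has a different hypothesis, which involves events of every rank.

**Borrowed techniques.** The use of expanders for near additivity originates in [5]. Dilating effects to orthogonal projectors, and comparing two projectors through an equidistant third, are devices from the exact Gleason theory [20, 21]. Trace-norm Poincaré inequalities such as (3) below are known from the work of Matoušek, Ozawa, Ricard and Naor [22–25]. We include a proof to fix the constant. The algebra in the proof of Theorem VI.1 is Herstein's [26], which Molnár applied to Wigner's theorem [27].

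## IX. Conclusions and future work

In dimension at least three, classical coherence within each measurement forces a nearly precise subject to follow Born's rule nearly. The error is linear in her imprecision and independent of the dimension. Updating, evolution and independence have dimension-free approximate forms as well.

The constants are far from practical. Our proof gives $2\cdot10^9$ in Theorem IV.1 for $n\ge12$, and no explicit value for $3\le n\le11$. We have not determined whether the square root in Theorem V.1 is necessary. Theorem VII.1 controls product events only. Finally, as in [1], the Hilbert-space description of events and of composite systems is assumed.

## Appendix: Propositions and proofs

### 1. Results in Section IV

For a real function $g$ on a subset of a real vector space, let $d(g)$ be its uniform distance from the restrictions of linear functionals.

**Lemma A.1.** *(a) There is a linear $L$ with $|g-L|\le\kappa$ if and only if*
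$$\Big|\sum_i\lambda_ig(X_i)\Big|\le\kappa\sum_i|\lambda_i|\quad\text{for every finite relation }\sum_i\lambda_iX_i=0.\tag{2}$$

*(b) Let $g$ be odd on the unit ball of a normed space, and bounded on its finite-dimensional sections. Suppose that $|\sum_{i=1}^Ng(X_i)|\le\kappa N$ whenever $\sum_{i=1}^NX_i=0$, for all sufficiently large even $N$. Then (2) holds.*

*Proof.* (a) Necessity is clear. Conversely, by Hahn–Banach, extend $\lambda\mapsto\sum\lambda_ig(X_i)$ from the relations to all finitely supported $\lambda$, keeping the bound $\kappa\|\lambda\|_{\ell^1}$. The extension is given by a function $b$ with $|b|\le\kappa$. Since $g-b$ annihilates all relations, it is the restriction of a linear functional.

(b) By oddness and scaling, assume that $\lambda_1,\dots,\lambda_\ell\ge0$ sum to one. Take $\lfloor t\lambda_i\rfloor$ copies of each $X_i$. Their sum $Z$ has norm at most $\ell$. Append $\ell$ copies of $-Z/\ell$, and a zero if needed for parity. Apply the hypothesis, divide by $t$ and let $t\to\infty$. ∎

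Put $s(t)=1$ for $t\ge0$ and $s(t)=-1$ for $t<0$, and let $r(t)=s(t)\sqrt{|t|}$.

**Lemma A.2.** *For $A,B\in\mathcal H_n$ we have $\|r(A)-r(B)\|_2^2\le4\|A-B\|_1$.*

*Proof.* Let $A=\sum a_kP_k$ and $B=\sum b_lQ_l$ be spectral decompositions, and put $D=A-B$. The left side equals
$$\sum_{k,l}\big(r(a_k)-r(b_l)\big)^2\operatorname{Tr}(P_kQ_l).$$
If $s(a)\ne s(b)$, then $(r(a)-r(b))^2\le(a-b)(s(a)-s(b))$. These terms therefore contribute at most $\operatorname{Tr}\big(D(s(A)-s(B))\big)\le2\|D\|_1$.

Let $T=(s(A)+s(B))/2$. The remaining terms sum to $\Sigma=\||A|^{1/2}T-T|B|^{1/2}\|_2^2$, and
$$|A|T-T|B|=\tfrac12\big(D+s(A)Ds(B)\big).$$
Set $Z=|A|\oplus|B|$ and $b=\begin{pmatrix}0&T\\T&0\end{pmatrix}$. Then $\|[Z^{1/2},b]\|_2^2=2\Sigma$ and $\|[Z,b]\|_1\le2\|D\|_1$.

Following [24], take the unitary $u=(b-i)(b+i)^{-1}$. For every $Y$,
$$[Y,u]=2i(b+i)^{-1}[Y,b](b+i)^{-1}.$$
Since $b$ is a Hermitian contraction, this gives $\|[Y,b]\|_2\le\|[Y,u]\|_2$ and $\|[Y,u]\|_1\le2\|[Y,b]\|_1$. The Powers–Størmer inequality [28] states that $\|X^{1/2}-Y^{1/2}\|_2^2\le\|X-Y\|_1$ for $X,Y\ge0$. Hence
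$$2\Sigma\le\|u^\dagger Z^{1/2}u-Z^{1/2}\|_2^2\le\|u^\dagger Zu-Z\|_1\le4\|D\|_1.$$
So the remaining terms also contribute at most $2\|D\|_1$. ∎

For every sufficiently large even $N$, there is a 3-regular bipartite multigraph on $N$ vertices whose second largest adjacency eigenvalue is at most $2\sqrt2$ [29]. Fix one and orient its edges.

**Lemma A.3.** *Let $X_1,\dots,X_N\in\mathcal H_n$ have norm at most one and sum zero. There are $Y_e\in\mathcal H_n$, indexed by the edges, with $\|Y_e\|\le24$ and*
$$X_i=\sum_{e\text{ leaving }i}Y_e-\sum_{e\text{ entering }i}Y_e.$$

*Proof.* Let $A_1,\dots,A_N\in\mathcal H_n$, and let $Z\in\mathcal H_n$ minimise $\sum_i\operatorname{Tr}|A_i-Z|^{3/2}$. The gradient vanishes at $Z$, so the matrices $r_i=r(A_i-Z)$ sum to zero. The graph Laplacian has spectral gap at least $3-2\sqrt2>1/6$. With Lemma A.2 this gives
$$\sum_i\|A_i-Z\|_1=\sum_i\|r_i\|_2^2\le6\sum_{e=ij}\|r_i-r_j\|_2^2\le24\sum_{e=ij}\|A_i-A_j\|_1.\tag{3}$$
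Consequently
$$\sum_i\operatorname{Tr}(A_iX_i)=\sum_i\operatorname{Tr}\big((A_i-Z)X_i\big)\le24\sum_{e=ij}\|A_i-A_j\|_1.$$
The right side is the support function, at $(A_i)$, of the compact convex set of tuples having the required form. By the separation theorem, $(X_i)$ belongs to that set. ∎

**Proof of Theorem IV.2.** For Hermitian $X$ with $\|X\|\le1$, put $g(X)=h(X_+)-h(X_-)$, where $X_\pm$ are the positive and negative parts. This function is bounded and odd. If $\|X\|+\|Y\|\le\frac12$, then
$$(X+Y)_++X_-+Y_-=(X+Y)_-+X_++Y_+$$
is an effect. Expanding $h$ on both sides gives $|g(X+Y)-g(X)-g(Y)|\le4\delta$. Repeated addition also gives $|g(X)-144\,g(X/144)|\le2\cdot143\,\delta$.

Take $X_i$ and $Y_e$ as in Lemma A.3. Each $X_i/144$ is a sum of three terms $\pm Y_e/144$ of norm at most $\frac16$. Therefore
$$\Big|g(X_i)-144\sum_{e\ni i}g(\pm Y_e/144)\Big|\le(286+144\cdot8)\delta=1438\,\delta.$$
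On summing over $i$, the two terms belonging to each edge cancel because $g$ is odd. By Lemma A.1, $g$ is within $1438\,\delta$ of a linear functional. On effects, $|h-g|=|h(0)|\le\delta$. ∎

From now on $\mu$ is bounded and $\varepsilon$-additive. For an isometry $V\in\mathbb C^{n\times k}$ write $\mu[V]=\mu(VV^\dagger)$. If $a,b\in\mathbb C^{n\times k}$ satisfy $a^\dagger b=0$ and $a^\dagger a+b^\dagger b=I$, then $a\pm b$ are isometries, and we put
$$m(a,b)=\mu[a+b]+\mu[a-b].$$

**Lemma A.4.** *Let $6k\le n$ and $a^\dagger a=c^\dagger c=I-b^\dagger b=I-f^\dagger f$. Suppose that the ranges of $a,c$ are orthogonal to those of $b,f$. Then*
$$\square(a,c;b,f):=m(a,b)-m(c,b)-m(a,f)+m(c,f)$$
*has modulus at most $32\varepsilon$.*

*Proof.* First suppose that all four ranges are mutually orthogonal. Put $p_\pm=(a\pm c)/\sqrt2$ and $t_\pm=(b\pm f)/\sqrt2$. For $\sigma=\pm1$, the isometries $a+\sigma b$ and $c+\sigma f$ have orthogonal ranges. So do $p_++\sigma t_+$ and $p_-+\sigma t_-$, and both pairs span the same subspace. Hence
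$$|m(a,b)+m(c,f)-m(p_+,t_+)-m(p_-,t_-)|\le4\varepsilon.$$
Exchanging $b$ and $f$ only changes the sign of $t_-$, which does not affect $m(p_-,t_-)$. So $|\square|\le8\varepsilon$ in this case.

In general, choose $a',b'$ with $a'^\dagger a'=a^\dagger a$ and $b'^\dagger b'=b^\dagger b$, whose ranges are orthogonal to each other and to those of $a,b,c,f$. This is possible because $6k\le n$. Then
$$\square(a,c;b,f)=\square(a,a';b,b')+\square(a',c;b,b')+\square(a,a';b',f)+\square(a',c;b',f),$$
and the first case applies to each term. ∎

For a unitary $U$, put $(T_U\mu)(P)=\mu(UPU^\dagger)$. The seminorm $d$ is invariant under $T_U$.

**Lemma A.5.** *Let $E$ be a projector of rank $k$, with $1\le k\le n/6$, and let $S=I-2E$. Let $U$ be a unitary equal to the identity on $\ker E$. Then $\nu=(1+T_S)(1-T_U)\mu$ satisfies $d(\nu)\le c_0\varepsilon$, where $c_0=1.5\cdot10^5$.*

*Proof.* The function $\nu$ is bounded and $4\varepsilon$-additive. It vanishes on projectors $Q\le I-E$, since $S$ and $U$ fix them.

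*Step 1: $\nu(P)$ nearly depends only on $EPE$.* Let $P=VV^\dagger$ and $P'=WW^\dagger$ have rank $k$, with $EPE=EP'E$. Then $(EV)(EV)^\dagger=(EW)(EW)^\dagger$. After multiplying $W$ on the right by a unitary, we may assume that $EV=EW=a$. With $b=V-a$ and $f=W-a$,
$$\nu(P)=m(a,b)-m(Ua,b),\qquad\nu(P')=m(a,f)-m(Ua,f).$$
By Lemma A.4, $|\nu(P)-\nu(P')|\le32\varepsilon$.

*Step 2: dilation.* Let $A,B\ge0$ with $A+B\le E$. The map
$$\xi\mapsto\big(A^{1/2}\xi,\ B^{1/2}\xi,\ (E-A-B)^{1/2}\xi\big)$$
is an isometry from $\operatorname{ran}E$ into $(\operatorname{ran}E)^3$. Embed the latter space isometrically in $\mathbb C^n$ so that this map becomes the inclusion. The first two summands give orthogonal rank-$k$ projectors $P,Q$ with $EPE=A$ and $EQE=B$.

In particular, for each $0\le A\le E$ we can choose a rank-$k$ projector $P_A$ with $EP_AE=A$. Define $h(A)=\nu(P_A)$.

*Step 3: near additivity of $h$.* Take $P,Q$ as in Step 2. The range of $P+Q$ meets $\ker E$ in dimension at least $k$. Thus $P+Q=P'+Q'$, where $P',Q'$ are orthogonal rank-$k$ projectors and $Q'\le I-E$. We have $EP'E=A+B$ and $|\nu(P)+\nu(Q)-\nu(P')|\le8\varepsilon$. Applying Step 1 three times gives
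$$|h(A)+h(B)-h(A+B)|\le104\,\varepsilon.$$

*Step 4: arbitrary rank.* Any projector $P$ can be brought to rank $k$ by removing or adding a projector below $I-E$. Indeed,
$$\dim(\operatorname{ran}P\cap\ker E)\ge\operatorname{rank}P-k,\qquad\dim(\ker P\cap\ker E)\ge k-\operatorname{rank}P.$$
This leaves $EPE$ unchanged and changes $\nu$ by at most $4\varepsilon$. Hence $|\nu(P)-h(EPE)|\le36\varepsilon$ for all $P$. Theorem IV.2, applied on $\operatorname{ran}E$, now gives $d(\nu)\le(36+1440\cdot104)\varepsilon\le c_0\varepsilon$. ∎

**Proposition A.6.** *If $n\ge12$, then $d(\mu)\le2\cdot10^9\,\varepsilon$.*

*Proof.* We may assume that $\varepsilon>0$. Call a nonzero projector *small* if its rank is at most $\lfloor n/12\rfloor$. Since $n\le23\lfloor n/12\rfloor$, every projector is a sum of at most 23 orthogonal small ones.

*Step 1: reflections.* Let $E_1$ be small, and complete it to a decomposition $I=E_1+\dots+E_J$ into small projectors, with $J\le24$. The operators $T_j=T_{I-2E_j}$ are commuting involutions with product $T_{-I}=1$. For $j\ge2$,
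$$(1+T_1T_j)(1-T_1)=(1-T_1)(1-T_j).$$
Lemma A.5, with $E=E_1+E_j$ and $U=I-2E_1$, therefore gives $d\big((1-T_1)(1-T_j)\mu\big)\le c_0\varepsilon$. By telescoping,
$$\sum_{j=2}^JT_2\cdots T_{j-1}(1-T_1)(1-T_j)=(1-T_1)(1-T_2\cdots T_J)=2(1-T_1).$$
So $d((1-T_1)\mu)\le\frac{23}2c_0\varepsilon$.

*Step 2: all unitaries.* If $U$ is the identity on $\ker E_1$, then
$$2(1-T_U)=(1+T_1)(1-T_U)+(1-T_U)(1-T_1).$$
Lemma A.5 and Step 1 give $d((1-T_U)\mu)\le12c_0\varepsilon$. By the spectral theorem, every unitary is a product of at most 23 such unitaries, for suitable small projectors. Hence
$$d(T_U\mu-\mu)\le\kappa:=276\,c_0\varepsilon\quad\text{for every unitary }U.\tag{4}$$

*Step 3: a measurable approximation.* Let $R_U$ realise the bound (4). Testing it on its spectral projectors gives $\|R_U\|_1\le L:=4\sup|\mu|+2\kappa$. Let $Q=WPW^\dagger$ with $W$ unitary. Applying (4) at $P$ and at $Q$, with $U=W^j$, gives
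$$\big|T_{W^{j+1}}\mu(P)-T_{W^j}\mu(P)-\mu(Q)+\mu(P)\big|\le2\kappa+L\|P-Q\|.$$
Average over $0\le j<N$ and let $N\to\infty$. The first two terms telescope and $\mu$ is bounded, so
$$|\mu(P)-\mu(Q)|\le2\kappa+L\|P-Q\|.$$
Partition the projectors of each rank into finitely many Borel sets of diameter at most $\kappa/L$, and sample $\mu$ once in each. This gives a Borel function $\mu'$ with $|\mu-\mu'|\le3\kappa$.

*Step 4: averaging.* Let $\bar\mu=\int T_U\mu'\,dU$, with Haar probability measure. We have $d(T_U\mu'-\mu')\le7\kappa$ for all $U$. Condition (2) is preserved by integration, so $d(\bar\mu-\mu')\le7\kappa$.

The function $\bar\mu$ depends only on the rank and is $\delta$-additive, with $\delta=\varepsilon+9\kappa$. Write
$$v(\operatorname{rank}P)=\bar\mu(P)-\bar\mu(I)\operatorname{Tr}(P)/n,$$
and let $M=|v(k)|$ be the maximum of $|v|$. Since $v(n)=0$, we have $|v(n-k)|\ge M-\delta$. Doubling the smaller of $k$ and $n-k$ gives $2(M-\delta)\le M+\delta$. So $d(\bar\mu)\le M\le3\delta$.

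Altogether $d(\mu)\le3\kappa+7\kappa+3\delta=37\kappa+3\varepsilon<2\cdot10^9\,\varepsilon$. ∎

**Proposition A.7.** *For each fixed $n\ge3$ there is a finite $c(n)$ such that $d(\mu)\le c(n)\varepsilon$ for all bounded $\varepsilon$-additive $\mu$ on $\mathcal P_n$.*

*Proof.* Suppose not. After subtracting best linear approximants and rescaling, we obtain $\varepsilon_k$-additive functions $\mu_k$ with $\varepsilon_k\to0$ and $\sup|\mu_k|=d(\mu_k)=1$. All limits below are along a fixed free ultrafilter.

For any unitaries $U_k$, the pointwise limit of $T_{U_k}\mu_k$ is additive and bounded by one. Adding the rank makes it nonnegative. Gleason's theorem [3] states that a nonnegative additive function on $\mathcal P_n$, $n\ge3$, is the restriction of a linear functional. So the limit is $P\mapsto\operatorname{Tr}(PR)$, with $\|R\|_1\le2$. Let $R_0$ be the matrix obtained for $U_k=I$.

The angle between rank-one projectors $x,y$ is $\arccos\sqrt{\operatorname{Tr}xy}$. Pairs at a given angle $\alpha$ are unitarily equivalent and have $\|x-y\|=\sin\alpha$. Thus every sequence of pairs at angle $\alpha$ satisfies
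$$\lim|\mu_k(x_k)-\mu_k(y_k)|\le2\sin\alpha.$$

Now let $x_k$ be any sequence of rank-one projectors, with limit $x$, and fix $0<\alpha<\pi/4$. If $x_k$ is within angle $\alpha$ of $x$, some $y_k$ is at angle $\alpha$ from both. Indeed, the sphere of radius $\alpha$ about $x$ is connected, and the angle to $x_k$ takes values on it both at most and at least $\alpha$. Hence $\lim|\mu_k(x_k)-\mu_k(x)|\le4\sin\alpha$. Since $\alpha$ is arbitrary,
$$\lim\big(\mu_k(x_k)-\operatorname{Tr}(x_kR_0)\big)=0.$$
The sequence $x_k$ was arbitrary, so the convergence is uniform on rank-one projectors. As $n$ is fixed, near additivity makes it uniform on $\mathcal P_n$. This contradicts $d(\mu_k)=1$. ∎

**Proof of Theorem IV.1.** Take $C_0=\max\{2\cdot10^9,c(3),\dots,c(11)\}$. For the last statement put $\kappa=C_0\varepsilon$. If $\kappa\ge1$, any density matrix will do. Otherwise, testing $R$ on $I$ and on its spectral projectors gives $\operatorname{Tr}R_-\le\kappa$ and $|\operatorname{Tr}R_+-1|\le\kappa$. Replacing $R$ by $R_+/\operatorname{Tr}R_+$ changes each $\operatorname{Tr}(PR)$ by at most $2\kappa$. ∎

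**Proof of Theorem IV.3.** (a) Orthogonal events $P,Q$ belong to a common measurement. Its credal set gives
$$\underline{\mathbb P}(P)+\underline{\mathbb P}(Q)\le\underline{\mathbb P}(P+Q)\le\underline{\mathbb P}(P)+\overline{\mathbb P}(Q).$$
So $\underline{\mathbb P}$ is $\varepsilon$-additive on events. By Theorem IV.1, some density matrix $\rho$ approximates it on events to within $3C_0\varepsilon$.

Let $p$ belong to the credal set of any measurement. On each event of that measurement, $p$ differs from the Born distribution of $\rho$ by at most $3C_0\varepsilon+\varepsilon=C\varepsilon$. The two expectations of a gamble $G$ on that measurement therefore differ by at most $C\varepsilon\operatorname{osc}G$. Minimising over $p$ gives (1).

(b) Write $\mathcal K=\bigcap_t\mathcal K_t$, where each $\mathcal K_t$ has imprecision at most $\varepsilon$ and is represented by $\rho_t$. The sets $\{c:G-cI\in\mathcal K_t\}$ are lower half-lines, so $\underline{\mathbb P}=\inf_t\underline{\mathbb P}_t$. Take for $\mathcal M$ the closed convex hull of the $\rho_t$.

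(c) An SDG is open, and it equals $\mathcal M^\circ=\bigcap_{\rho\in\mathcal M}\{\rho\}^\circ$. Each $\{\rho\}^\circ$ is an LDG of imprecision zero. Conversely, if $\mathcal K$ is $0$-resolvable, (b) gives $\underline{\mathbb P}(G)=\min_{\mathcal M}\operatorname{Tr}(G\rho)$, so $\mathcal M^\circ\subseteq\mathcal K$. If $G-\Delta\in\mathcal K$ with $\Delta>0$, then $\operatorname{Tr}(G\rho)\ge\operatorname{Tr}(\Delta\rho)>0$ on $\mathcal M$. Openness therefore gives $\mathcal K\subseteq\mathcal M^\circ$. ∎

A Banach space is a *K-space* if every homogeneous scalar function $f$ with $|f(x+y)-f(x)-f(y)|\le\|x\|+\|y\|$ is within a constant multiple of $\|x\|$ of a linear functional, not necessarily continuous.

**Corollary A.8.** *The bounded operators and the compact operators on a complex Hilbert space are K-spaces.*

*Proof.* Lemma A.3 holds in both spaces with constant 25. To see this, apply it to the compressions $EX_iE$, where $E$ is a finite-rank projector. For bounded operators, take a weak operator limit of the $Y_e$ along a subnet as $E\uparrow I$. For compact operators, choose $E$ with $\|X_i-EX_iE\|\le1/N$ and route these remainders along a spanning tree.

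On Hermitian elements we then have $|f(X_i)-\sum_{e\ni i}f(\pm Y_e)|\le125$, so $|\sum_if(X_i)|\le125N$. Expanding in a basis shows that $f$ is bounded on finite-dimensional balls. Apply Lemma A.1 to its real and imaginary parts. Finally, if $x=A+iB$ with $A,B$ Hermitian, then $|f(x)-f(A)-if(B)|\le2\|x\|$. ∎

### 2. Results in Section V

**Proof of Theorem V.1.** Put $\eta=C\varepsilon$ and $\sigma=E\rho E/q$. Let $Q\le E$ be a projector and let $c\in[0,1]$. The gamble $E(Q-cI)=Q-cE$ has stake at most one. By (1), it belongs to $\mathcal K$ if $\operatorname{Tr}(Q\rho)-cq>\eta$, and in that case $Q-cI\in\mathcal K'$. Hence $\underline{\mathbb P}{}'(Q)\ge\operatorname{Tr}(Q\sigma)-\eta/q$, and so
$$\operatorname{Tr}(Q\rho')\ge\operatorname{Tr}(Q\sigma)-2\eta/q.$$
Take $Q$ to be the support of the positive part of $\sigma-E\rho'E$. This matrix has nonnegative trace, so $\|\sigma-E\rho'E\|_1\le4\eta/q$.

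For $c<1$ we have $E(E-cI)=(1-c)E\in\mathcal K$. Thus $\underline{\mathbb P}{}'(E)=1$ and $\operatorname{Tr}((I-E)\rho')\le\eta$. By Cauchy–Schwarz, each term on the right of
$$\rho'-E\rho'E=(I-E)\rho'+E\rho'(I-E)$$
has trace norm at most $\sqrt\eta$. The triangle inequality completes the proof. ∎

### 3. Results in Section VI

We use Farah's theorem [30, Theorem 5.1], in the form given in [31, Theorem 1.9]. Consider a map between finite-dimensional C\*-algebras that, on the unit ball, is bounded by $1+\delta$ and preserves sums, products, adjoints and multiplication by scalars of modulus at most one, each to within $\delta$. If $\delta$ is below an absolute constant, then on the unit ball the map is within an absolute multiple of $\delta$ of a \*-homomorphism.

**Proof of Theorem VI.1.** Two projectors are at distance at most one, so we may assume that $\varepsilon$ is below a suitable absolute constant. By compactness of the unitary group we may also assume that $\varepsilon>0$. Write $X\approx Y$ for $\|X-Y\|=O(\varepsilon)$. All matrices below have absolutely bounded norms, and all implied constants are absolute.

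*Step 1: a nearly linear extension.* Apply Theorem IV.1 to $P\mapsto\xi^\dagger\phi(P)\xi$ for each unit vector $\xi$. For real $\lambda_i$ this gives
$$\Big\|\sum_i\lambda_i\phi(P_i)\Big\|\le C_0\varepsilon\sum_i|\lambda_i|\quad\text{whenever }\sum_i\lambda_iP_i=0.\tag{5}$$
Let $A\in\mathcal H_n$ have distinct eigenvalues $a_1<\dots<a_J$. Let $P_j$ be its spectral projector for $[a_j,\infty)$, and put $t_1=a_1$ and $t_j=a_j-a_{j-1}$ for $j>1$. Then $A=\sum t_jP_j$ and $\sum|t_j|\le3\|A\|$. Define
$$\Phi(A)=\sum_jt_j\phi(P_j),\qquad\Phi(A+iB)=\Phi(A)+i\Phi(B).$$
Since $\|\phi(0)\|\le\varepsilon<1$, we have $\phi(0)=0$, so $\Phi$ extends $\phi$. By (5), it preserves sums, scalar multiples and adjoints up to $\approx$. Also $\|\Phi(A)\|\le1$ when $A$ is an effect.

*Step 2: Jordan products.* Write $a\circ b=ab+ba$. For $P\le Q$, put $p=\phi(P)$ and $p'=\phi(Q-P)$. Since $p+p'\approx\phi(Q)$, squaring gives $Z:=p\circ p'\approx0$. Then $pp'=pZ-\frac12pZp\approx0$, so $\phi(P)\phi(Q)\approx\phi(P)\approx\phi(Q)\phi(P)$. With (5) this yields
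$$\Phi(A)^2\approx\sum_{j,l}t_jt_l\,\phi(P_jP_l)\approx\Phi(A^2).$$
By polarisation, $\Phi(a\circ b)\approx\Phi(a)\circ\Phi(b)$ for all matrices $a,b$. The identity
$$2(abc+cba)=(a\circ b)\circ c+(c\circ b)\circ a-(a\circ c)\circ b$$
shows that $\Phi$ also preserves $abc+cba$ up to $\approx$.

*Step 3: one of two defects is small.* Put $\alpha=\Phi(a)$, $\beta=\Phi(b)$ and $\gamma=\Phi(ab)$. Define
$$D=D(a,b)=\gamma-\alpha\beta,\qquad D'=D'(a,b)=\gamma-\beta\alpha,$$
and let $\Lambda(y)=DyD'+D'yD$. For $y=\Phi(x)$, Step 2 gives
$$\begin{aligned}\Lambda(y)&=2\gamma y\gamma-\gamma y(\alpha\circ\beta)-(\alpha\circ\beta)y\gamma+\alpha\beta y\beta\alpha+\beta\alpha y\alpha\beta\\&\approx\Phi\big(2abxab-abx(a\circ b)-(a\circ b)xab+abxba+baxab\big)=\Phi(0)=0.\end{aligned}$$
As $\phi$ is onto, this holds for every projector $y$. The map $\Lambda$ is linear, so the decomposition in Step 1 gives $\|\Lambda\|=O(\varepsilon)$. Now
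$$2DyD'zD=\Lambda(y)zD+Dy\Lambda(z)-\Lambda(yDz).$$
Choose rank-one contractions $y,z$ for which the left side has norm $2\|D\|^2\|D'\|$. We obtain
$$\|D(a,b)\|\,\|D'(a,b)\|=O(\varepsilon).\tag{6}$$

*Step 4: the same defect is always small.* There are two projectors whose commutator has norm $\frac12$. Take preimages $a',b'$ of them under $\phi$. Then $\|D'(a',b')-D(a',b')\|=\frac12$. Replacing $\phi(P)$ by its transpose exchanges $\|D\|$ and $\|D'\|$, so we may assume that $\|D'(a',b')\|\ge\frac14$.

Let $a,b$ be contractions, and consider the five points $t=0,\pm1,\pm2$. At these points, $D(a+ta',b+tb')$ and $D'(a+ta',b+tb')$ agree up to $\approx$ with matrix polynomials in $t$ of degree at most two. The first has constant coefficient $D(a,b)$, and the second has $t^2$ coefficient $D'(a',b')$.

By Lagrange interpolation, for small $\varepsilon$, any three of the points include one where the second has norm above a positive absolute constant. This therefore happens at three or more of the five points. At those points the first is $\approx0$, by (6). Interpolating again gives $D(a,b)\approx0$.

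*Step 5: conclusion.* The map $\Phi$ is now multiplicative up to $\approx$. For a contraction $x$, it follows that $\|\Phi(x)\|^2\le\|\Phi(x^\dagger x)\|+O(\varepsilon)\le1+O(\varepsilon)$. By Farah's theorem, $\Phi$ is within $O(\varepsilon)$ of a \*-endomorphism of $\mathbb C^{n\times n}$. This endomorphism is nonzero because $\phi$ is onto, so it is a unitary conjugation. If we transposed in Step 4, undoing the transposition gives an anti-unitary conjugation on Hermitian matrices. ∎

### 4. Results in Section VII

**Proof of Theorem VII.1.** The marginal inherits (L1)–(L4), and the first claim is (1) applied to $G\otimes I$.

For the second, put $\eta=C\varepsilon$, $a=\operatorname{Tr}(P\rho^A)$ and $b=\operatorname{Tr}(Q\rho^B)$. If $0\le c<a-\eta$, then $\underline{\mathbb P}((P-cI)\otimes I)>0$. The gamble $(P-cI)\otimes Q$ has stake at most one, so irrelevance and (1) give $\operatorname{Tr}((P\otimes Q)\rho)-cb\ge-\eta$. Letting $c\uparrow a-\eta$, we get
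$$\operatorname{Tr}((P\otimes Q)\rho)\ge ab-2\eta.$$
This inequality is trivial if $a\le\eta$. Replacing $P$ by $I-P$ gives the matching upper bound. ∎

## References

1. A. Benavoli, A. Facchini and M. Zaffalon, Quantum mechanics: The Bayesian theory generalized to the space of Hermitian matrices, *Phys. Rev. A* 94, 042106 (2016).
2. J. S. Bell, *Rev. Mod. Phys.* 38, 447 (1966).
3. A. M. Gleason, *J. Math. Mech.* 6, 885 (1957).
4. I. Pitowsky, *Stud. Hist. Phil. Mod. Phys.* 34, 395 (2003).
5. N. J. Kalton and J. W. Roberts, *Trans. Amer. Math. Soc.* 278, 803 (1983).
6. T. Kania, Approximate homomorphisms on orthomodular lattices, arXiv:2608.08723.
7. P. Walley, *Statistical Reasoning with Imprecise Probabilities* (Chapman and Hall, 1991).
8. I. Couso and S. Moral, *Int. J. Approx. Reason.* 52, 1034 (2011).
9. P. Busch, *Phys. Rev. Lett.* 91, 120403 (2003).
10. A. Benavoli, A. Facchini and M. Zaffalon, A Gleason-type theorem for any dimension based on a gambling formulation of quantum mechanics, arXiv:1606.03615.
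11. K. De Vos, G. de Cooman, A. Erreygers and J. De Bock, A decision-theoretic approach to dealing with uncertainty in quantum mechanics, arXiv:2503.20607.
12. C. Duarte, An incomplete-preference quantum Anscombe–Aumann representation, arXiv:2611.18233.
13. E. Hrushovski and I. Pitowsky, *Stud. Hist. Phil. Mod. Phys.* 35, 177 (2004).
14. G. Cassinelli and N. Zanghì, *Nuovo Cimento B* 73, 237 (1983).
15. U. Uhlhorn, *Ark. Fys.* 23, 307 (1963).
16. B. S. Ho and T. Kania, Halving the original Kalton–Roberts upper bound for nearly additive set functions, arXiv:2606.06807.
17. F. Cabello Sánchez, Nonlinear centralizers in homology II. The Schatten classes, arXiv:1910.08774.
18. J. Cuesta and M. M. Wolf, Are almost-symmetries almost linear?, arXiv:1812.10019.
19. S. Looi, Stability of isometries of quantum states, arXiv:2609.37133.
20. E. Christensen, *Commun. Math. Phys.* 86, 529 (1982).
21. L. J. Bunce and J. D. M. Wright, *Bull. Amer. Math. Soc.* 26, 288 (1992).
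22. J. Matoušek, *Israel J. Math.* 102, 189 (1997).
23. N. Ozawa, *Internat. J. Math.* 15, 557 (2004).
24. É. Ricard, *Arch. Math.* 104, 37 (2015).
25. A. Naor, *Geom. Topol.* 25, 1631 (2021).
26. I. N. Herstein, *Trans. Amer. Math. Soc.* 81, 331 (1956).
27. L. Molnár, An algebraic approach to Wigner's unitary-antiunitary theorem, arXiv:math/9808033.
28. R. T. Powers and E. Størmer, *Commun. Math. Phys.* 16, 1 (1970).
29. A. W. Marcus, D. A. Spielman and N. Srivastava, Interlacing families IV: Bipartite Ramanujan graphs of all sizes, *SIAM J. Comput.* 47, 2488 (2018).
30. I. Farah, *Ann. of Math.* 173, 619 (2011).
31. P. McKenney and A. Vignati, Ulam stability for some classes of C\*-algebras, arXiv:1601.05445.
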